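# Almost every three-interval exchange is not prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chaika and Eskin asked whether almost every exchange of three intervals is prime. We show that the answer is no. Almost every such map has continuum many factors, has no nontrivial prime factor, and embeds in a flow. The same holds for almost every interval exchange in an explicit class of permutations that occurs in every genus. These exchanges are also not simple, which answers Veech's simplicity question negatively for those permutations. For every irreducible permutation of genus at least two, all these conclusions hold on a residual set.

## 1. Introduction

Let $\mu$ be Lebesgue measure on $[0,1)$, and let $\mathrm{Aut}(\mu)$ be its automorphism group with the weak topology. A *factor* of $T\in\mathrm{Aut}(\mu)$ is an invariant sub-$\sigma$-algebra. The map $T$ is *prime* if its only factors are the trivial and the full $\sigma$-algebra. It is *2-simple* if each ergodic self-joining is either the product measure or is carried by the graph of an automorphism commuting with $T$.

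### Previous results

Veech [V2] introduced simplicity as a route to primeness, and asked whether almost every interval exchange transformation (IET) is 2-simple. Ferenczi, Holton and Zamboni [FHZ] proved that linearly recurrent 3-IETs have minimal self-joinings, and so are prime. These form a null set.

Chaika and Eskin [CE] proved that almost every 3-IET is not 2-simple, and asked:

> **[CE, Question 1]** Is almost every 3-IET prime?

They expected non-simplicity to be residual for more intervals, but wrote that they did not see how to reach almost every IET with a different permutation. Chaika and Kra [CK] then constructed a prime system with many self-joinings, so an abundance of joinings does not decide the question.

Within the group of interval exchanges, a typical IET has no roots and commutes only with its powers [Be]. A generic element of $\mathrm{Aut}(\mu)$ has roots [Ki], is not prime [A], embeds in a flow [RS], and generates a closed group containing many tori [S]. These last results do not apply to IETs, which form a meagre subset of $\mathrm{Aut}(\mu)$.

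### New results

Let $\pi$ be an irreducible permutation of $\{1,\dots,d\}$ and $\lambda$ a positive probability vector. The map $T_{\pi,\lambda}$ moves the $i$-th interval, of length $\lambda_i$, to position $\pi(i)$.

The suspension polygon has top vertices $P_0,\dots,P_d$ and bottom vertices $Q_0,\dots,Q_d$, with identifications
$$P_0\sim Q_0,\qquad P_d\sim Q_d,\qquad P_{i-1}\sim Q_{\pi(i)-1},\qquad P_i\sim Q_{\pi(i)}. \tag{1}$$
The equivalence classes are the *singularities*. A singularity $s$ has *order* $\#\{1\le i\le d-1:P_i\in s\}-1$. The orders sum to $2g-2$, where $g$ is the genus. Singularities of order zero are marked points. Put $s_L=[P_0]$ and $s_R=[P_d]$.

We call $\pi$ *hyperelliptic* if $g\ge2$ and its suspensions, with marked points forgotten, lie in a hyperelliptic component of a stratum. We call $\pi$ **separating** if $s_L\ne s_R$ and neither of the following exceptions occurs:

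- the set of singularities of odd order is exactly $\{s_L,s_R\}$;
- $\pi$ is hyperelliptic and both $s_L$ and $s_R$ have positive order.

Examples are $(3,2,1)$, $(5,3,2,4,1)$ and $(7,3,2,4,6,5,1)$, of genus 1, 2 and 3. There are separating permutations in every genus, and ones without marked points in every genus $g\ge3$.

Write $G(T)$ for the closure of $\{T^n:n\in\mathbb Z\}$ in $\mathrm{Aut}(\mu)$.

**Theorem 1.** *Let $\pi$ be separating, for instance $\pi=(3,2,1)$. For almost every $\lambda$, the map $T=T_{\pi,\lambda}$ has the following properties.*

*(a) Every element of $G(T)$, in particular $T$, is the time-one map of a flow contained in $G(T)$.*

*(b) Elements of finite order are dense in $G(T)$, and $G(T)$ contains a copy of the infinite torus $\mathbb T^{\mathbb N}$.*

*(c) $T$ has continuum many factors, and no nontrivial factor of $T$ is prime. In particular, $T$ is not prime.*

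*(d) $T$ is not 2-simple.*

**Theorem 2.** *For every irreducible $\pi$ of genus at least two, properties (a)–(d) hold for a residual set of $\lambda$.*

For three intervals, (d) is due to Chaika and Eskin. To my knowledge, (a)–(c) are new even for three intervals, and (d) is new in higher genus. We do not decide the almost-everywhere question for non-separating permutations such as $(4,3,2,1)$.

### Method

Our construction resembles the device behind Kim's examples [K, §§8–9]. There one prescribes a stretch of Rauzy–Veech induction at which some intervals are negligibly short. The induced map then shadows a simpler exchange, and return estimates pass from that model to $T$ through the towers.

Kim's model is the golden rotation. Ours is a periodic three-interval exchange whose middle interval is visited exactly $r$ times, in one short burst. A conserved linear relation among return times (compare [K, §7] and [V3]) makes each visit cost exactly one unit of time. This produces an approximate square root of $T^r$ that is only half as far from the identity as $T^r$ is. Iterating gives exact roots.

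The case $\pi=(3,2,1)$ is proved completely in §§2–4.

## 2. The halving property

For $R,S\in\mathrm{Aut}(\mu)$ put
$$\rho(R,S)=\int|Rx-Sx|\,dx,\qquad \|S\|=\rho(S,I).$$
The metric $\rho$ is right-invariant and induces the weak topology. The metric $\rho(R,S)+\rho(R^{-1},S^{-1})$ is complete. On the closed abelian group $G=G(T)$ its two terms agree. Hence $\rho$ is a complete invariant metric on $G$, and $\|RS\|\le\|R\|+\|S\|$.

An **$\varepsilon$-switch** for $T$ is a pair $(N,E)$, with $N\in\mathbb Z$ and $E$ measurable, such that each of
$$|\mu(E)-\tfrac12|,\qquad \mu(E\triangle TE),\qquad \int_E|T^Nx-x|\,dx,\qquad \int_{E^c}|T^{-N}x-x|\,dx$$
is less than $\varepsilon$.

We say that $T$ has the **halving property** if, for every integer $r\ge1$ and every $\varepsilon>0$, it has an $\varepsilon$-switch with $\|T^{2N-r}\|<\varepsilon$. The same then holds for all $r\in\mathbb Z$: use $(-N,E^c)$ for $-r$, and $N=0$ for $r=0$.

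**Proposition 3.** *An ergodic $T$ with the halving property satisfies (a)–(d).*

Fix such a $T$ for the rest of this section, and write $U_Sf=f\circ S$.

**Lemma 4.** *For every $S\in G$ there are $V_j\in G$ and sets $E_j$ such that $V_j^2\to S$, $1_{E_j}\to\frac12$ weakly in $L^2$, and*
$$\rho(V_j,R)\to\tfrac12\big(\rho(I,R)+\rho(S,R)\big)\qquad(R\in G), \tag{2}$$
$$\big\|U_{V_j}f-1_{E_j}f-1_{E_j^c}U_Sf\big\|_2\to0\qquad(f\in L^2). \tag{3}$$

*Proof.* Choose $r_j$ with $T^{r_j}\to S$, and $\varepsilon_j>0$ with $(|r_j|+1)\varepsilon_j\to0$. Take $\varepsilon_j$-switches $(N_j,E_j)$ with $\|T^{2N_j-r_j}\|<\varepsilon_j$, and put $V_j=T^{N_j}$. Then $V_j^2\to S$. Every weak limit point of $1_{E_j}$ is $T$-invariant with integral $\frac12$, so it equals $\frac12$.

Dropping the index $j$, we have
$$\int_{E^c}|T^Nx-T^rx|\,dx\le\|T^{2N-r}\|+\int_{T^rE^c}|T^{-N}y-y|\,dy\le(2+|r|)\varepsilon .$$
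Therefore
$$\int_{E_j}|V_jx-x|\,dx+\int_{E_j^c}|V_jx-Sx|\,dx\to0 .$$
Together with the weak convergence of $1_{E_j}$, this gives (2). It gives (3) for $f\in C[0,1]$ by uniform continuity, and then for all $f$ by density. ∎

### Proof of (a)

We first show that every $S\in G$ has, for each $\delta>0$, a square root $R\in G$ with
$$\|R\|<\tfrac12\|S\|+\delta. \tag{4}$$
Choose $\delta_k>0$ with $\sum_k\delta_k<\delta/2$, and put $S_0=S$. By Lemma 4, with $R=I$ in (2), we can successively choose $R_k\in G$ such that
$$\|R_k\|<\tfrac12\|S_k\|+\delta_k,\qquad S_{k+1}:=S_kR_k^{-2},\qquad \|S_{k+1}\|<\delta_k .$$
The product $R=\prod_kR_k$ converges, satisfies $R^2=S$, and obeys (4).

Applying (4) repeatedly, we find $H_0=S,H_1,H_2,\dots$ in $G$ with $H_{k+1}^2=H_k$ and $2^k\|H_k\|<\|S\|+\delta$. The formula $\phi_{a/2^k}=H_k^a$ defines a homomorphism on the dyadic rationals with
$$\phi_1=S,\qquad \|\phi_t\|\le(\|S\|+\delta)|t|. \tag{5}$$
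By completeness it extends to a continuous homomorphism $\mathbb R\to G$, that is, to a flow, and (5) still holds. In particular, $G$ is connected. ∎

### Proof of (b)

Fix $a\in\mathbb Z$ and $\delta>0$. The halving property with $r=1$ provides $q=|2N-1|\ge1$ with $\|T^{aq}\|<\delta$. By (5), $T^{aq}$ has a $q$-th root $R\in G$ with $\|R\|\le\delta$. Then $T^aR^{-1}$ has finite order and lies within $\delta$ of $T^a$. So elements of finite order are dense.

Next let $S\in G$, $S\ne I$. The limit in (2) is always at least $\|S\|/2$. Choosing first one term of the sequence $V_j$ and then a much later one, we obtain $V,V'\in G$ with
$$\|V\|,\|V'\|<\|S\|,\qquad \|V'V^{-1}\|>\|S\|/3,\qquad \|(V'V^{-1})^2\|<\|S\|/3 .$$
By (4), $(V'V^{-1})^2$ has a square root $R$ with $\|R\|<\|S\|/3$. Thus $V'V^{-1}R^{-1}$ is a nontrivial involution of norm less than $3\|S\|$.

Since $G$ is connected and nontrivial, $\|S\|$ can be taken arbitrarily small. The flow (5) through an involution has period 2. Hence there are nontrivial continuous homomorphisms $\chi_k:\mathbb T\to G$ with $\sup_t\|\chi_k(t)\|\le2^{-k}$.

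Their product is a continuous homomorphism $\mathbb T^{\mathbb N}\to G$. Let $\Gamma$ be its compact image. The dual of $\Gamma$ is a subgroup of a countable free abelian group, so it is free. Thus $\Gamma$ is a torus of finite or countable dimension. It has arbitrarily small nontrivial subgroups, so $\Gamma\cong\mathbb T^{\mathbb N}$. ∎

### Proof of (c)

Let $\mathcal F$ be a nontrivial factor. It is $G$-invariant, because $L^2(\mathcal F)$ is closed. By ergodicity $T$ acts nontrivially on $\mathcal F$. By (b), so does some $S\in G$ of finite order $q$.

The factor $\mathcal F$ is nonatomic. Otherwise it would be finite by ergodicity, and the connected group $G$ would act trivially on it.

The $S$-invariant sets of $\mathcal F$ form a factor strictly smaller than $\mathcal F$. This factor is nontrivial, since it contains $\bigcup_{i<q}S^iB$ for any $B\in\mathcal F$ with $0<\mu(B)<1/q$. So $\mathcal F$ is not prime.

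To count factors, consider the characters of $\Gamma$ that occur in $L^2(\mu)$. By truncation, each has a bounded nonzero eigenfunction. If $f,f'$ are two such functions, then $f\cdot\overline{f'\circ T^n}\ne0$ for some $n$, by ergodicity. So the occurring characters form a group. As $\Gamma$ acts faithfully, this group is all of $\widehat\Gamma$.

The characters occurring in the factor fixed by a closed subgroup $\Gamma'\le\Gamma$ are therefore exactly those that annihilate $\Gamma'$. Hence the continuum many closed subgroups of $\Gamma$ give distinct factors. ∎

### Proof of (d)

The idea of building an ergodic joining by repeated switching comes from [CE]. An exact involution makes the argument short.

Identify self-joinings with Markov operators commuting with $U_T$. Let $S\in G$ be a nontrivial involution, and put $\Pi=\frac12(I+U_S)$. For the sequence $V_j$ of Lemma 4, (3) gives
$$U_{V_j}\Pi\to\Pi\ \text{ strongly},\qquad U_{V_j}(I-U_S)\to0\ \text{ weakly}. \tag{6}$$

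Let $\mathcal X$ be the strong closure of $\{U_R\Pi:R\in G\}$. It is a completely metrizable space of self-joinings, and every $\Phi\in\mathcal X$ satisfies $\|\Phi f\|_2=\|\Pi f\|_2$ for all $f$. The projection $\Pi$ has a nonzero kernel, and its range contains nonzero functions of mean zero. So no element of $\mathcal X$ is a graph joining or the product joining. It remains to find an ergodic element.

Enumerate the indicators $\varphi_i$ of rational rectangles in $[0,1)^2$. For a self-joining $\nu$ put
$$D_i(\nu)=\inf_{L\ge1}\ \mathrm{Var}_\nu\Big(\frac1L\sum_{t<L}\varphi_i\circ(T\times T)^t\Big).$$
This is an infimum of continuous functions of $\nu$, so it is upper semicontinuous. By the mean ergodic theorem, it is the variance of the conditional expectation of $\varphi_i$ on the invariant sets. Thus $\nu$ is ergodic exactly when all $D_i(\nu)$ vanish.

By (6), $U_RU_{V_j}\Pi\to U_R\Pi$ in $\mathcal X$. Also by (6), $U_RU_{V_j}\Pi$ is the average of two ergodic graph joinings whose difference tends weakly to zero. Hence $D_i(U_RU_{V_j}\Pi)\to0$. Each set $\{D_i<1/k\}$ is therefore open and dense in $\mathcal X$, and Baire's theorem gives an ergodic element. This completes the proof of Proposition 3. ∎

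## 3. Shadowing a periodic exchange

We use labelled Rauzy–Veech induction, as in [K, §2] or [Y]. In one step, the last letters of the top and bottom rows compete, and the longer interval wins. The loser is reinserted in its row just after the winner, and the winner's return time is added to the loser's. We need the following standard facts [V1, Y].

**(R1)** A finite path in the Rauzy diagram has a nonnegative matrix $B\in SL_d(\mathbb Z)$. The length vectors following this path are the vectors $B^{\mathsf T}\lambda'$ with $\lambda'>0$. The resulting exchange has lengths $\lambda'$ and is the first return map to an interval $I'=\bigsqcup_\alpha I'_\alpha$. Its return times are $h=B(1,\dots,1)^{\mathsf T}$. The sets $T^sI'_\alpha$, $0\le s<h_\alpha$, partition $[0,1)$, and each such $T^s$ is a translation on $I'_\alpha$.

**(R2)** Each Rauzy diagram is strongly connected and has loops with positive matrix. It contains a *standard* permutation, meaning one with top row $A\cdots Z$ and bottom row $Z\cdots A$.

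**(R3)** For almost every $\lambda$, the map $T_{\pi,\lambda}$ is ergodic, and the simplices of length vectors following the first $k$ steps of its path shrink to $\lambda$. The normalized induction is conservative and ergodic. So almost every orbit visits every nonempty open set of lengths at every vertex of the diagram.

**Lemma 5.** *Let $\sigma$ be standard with outer letters $A,Z$, and let $C$ be any other letter. Given an integer $m\ge1$ and numbers $K\ge1$, $\varepsilon>0$, there is a nonempty open set $O$ of normalized length vectors with the following property.*

*Suppose the induction of $T$ reaches $\sigma$ with normalized lengths in $O$, and with $\max h_\alpha\le K\min h_\alpha$. Put*
$$\kappa=h_A+h_Z-h_C .$$
*Then $\|T^{h_A}\|<\varepsilon$, and $T$ has an $\varepsilon$-switch $(N,E)$ with $\|T^{2N-m\kappa}\|<\varepsilon$.*

*Proof.* Let $n>m+1$ be a large integer. All implied constants depend only on $m$ and $K$.

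**The model.** Put
$$\ell_A=2n^2-m-1,\qquad \ell_C=m,\qquad \ell_Z=2n-m,$$
and give every other letter length zero. The total length is $M=2n^2+2n-m-1$. The corresponding exchange of $[0,M)$ is
$$F_0x=\begin{cases}x+2n,& 0\le x<2n^2-m-1\quad(A),\\ x+2n-2n^2+1,&2n^2-m-1\le x<2n^2-1\quad(C),\\ x-2n^2+1,&2n^2-1\le x<M\quad(Z).\end{cases}$$
An integer $y\in[0,2n)$ first returns to $[0,2n)$ at $y+1 \bmod 2n$. Its itinerary until then is

- $A^nZ$, if $y<2n-m-1$;
- $A^{n-1}C$, if $2n-m-1\le y<2n-1$;
- $A^{n-1}Z$, if $y=2n-1$.

So the orbit $x_i=F_0^i(0)$ is periodic, with itinerary
$$W=(A^nZ)^{2n-m-1}\,(A^{n-1}C)^m\,A^{n-1}Z .$$
This word has length $M$, so the orbit visits each integer of $[0,M)$ once per period.

**Shadowing.** Put $\eta=1/(n(2M+1))$. Let $O$ be the set of positive probability vectors $\xi$ with $|M\xi-\ell|_1<\eta$. Rescale the induced map of $T$ to $[0,M)$ and call it $F$. The endpoints and translation amounts of its intervals $A,C,Z$ differ from those of $F_0$ by less than $\eta$.

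Let $J=[1/n,1-1/n)$. By induction on $i\le2M$, the map $F^i$ translates $J$ by an amount within $i\eta$ of $x_i$. Moreover, $F^iJ$ lies in $(x_i,x_i+1)$ and carries the same letter as $x_i$.

Return now to the original scale, in which a unit cell has length $u=|I'|/M\le1/M$. Let $t_i$ be the sum of the return times of the first $i$ letters of $WW$, and put $w=t_M$. By (R1), the intervals $T^tJ$, $0\le t<w$, are disjoint. Group them into
$$X_i=\bigcup_{t_i\le t<t_{i+1}}T^tJ\qquad(0\le i<M).$$
Each $X_i$ has measure at most $\max h_\alpha/w\le K/M$. Also, by (R1),
$$1=u\sum_\alpha h_\alpha M\xi_\alpha\le uw(1+K\eta).$$
Hence $\bigcup_iX_i$ has measure $uw(1-2/n)=1-O(1/n)$.

Suppose positions $i<M$ and $j<2M$ of $WW$ carry the same letter $\alpha$. A point of $X_i$ has the form $x=T^sF^iz$, with $z\in J$ and $0\le s<h_\alpha$. Then $T^{t_j-t_i}x=T^sF^jz$. Since $T^s$ is a translation on $I'_\alpha$,
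$$|T^{t_j-t_i}x-x|\le\frac{|x_j-x_i|+1}{M}\qquad(x\in X_i). \tag{7}$$

**Two rigidity times.** Taking $j=i+M$ in (7) gives $\|T^w\|=O(1/n)$.

For all but at most $4n$ indices $i<M$, positions $i$ and $i+1$ both carry $A$. For these, $t_{i+1}-t_i=h_A$ and $x_{i+1}-x_i=2n$. So (7) also gives $\|T^{h_A}\|=O(1/n)$.

Put $N=n(nh_A+h_Z)$. Counting the letters of $W$, we find
$$w=(2n^2-m-1)h_A+mh_C+(2n-m)h_Z=2N-h_A-m\kappa .$$
Therefore
$$\|T^{2N-m\kappa}\|\le\|T^w\|+\|T^{h_A}\|=O(1/n).$$

**The switch.** Put $p=n(n+1)$, and let $M'=(n+1)(2n-m-1)$ be the length of the prefix $(A^nZ)^{2n-m-1}$. Then $p<M'<2p$ and $t_p=N$. Define
$$E=\bigcup_{i<p}X_i=\bigcup_{t<N}T^tJ .$$
Clearly $\mu(E\triangle TE)\le2/M$.

For $0\le i<M'-p$, positions $i$ and $i+p$ carry the same letter, and
$$t_{i+p}-t_i=N,\qquad x_{i+p}-x_i=n.$$
So $T^N$ maps
$$E_0=\bigcup_{i<M'-p}X_i\subset E\qquad\text{onto}\qquad E_1=\bigcup_{p\le i<M'}X_i\subset E^c,$$
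and by (7) it moves each point of $E_0$ by $O(1/n)$.

The sets $E_0,E_1$ have equal measure. Together they omit only $(m+1)(2n+1)$ of the $X_i$, so each has measure $\frac12-O(1/n)$. Thus $(N,E)$ is an $O(1/n)$-switch. Taking $n$ large proves the lemma. ∎

## 4. A conserved defect

To use Lemma 5 for almost every $\lambda$, we need a vertex at which $\kappa=1$ on every visit.

Let $\alpha^-$ and $\alpha^+$ be the singularities at the left and right ends of side $\alpha$ of the polygon. Consider a Rauzy move with winner $\alpha$ and loser $\beta$. Before the move, $\alpha^+=\beta^+$. The move is a cut-and-paste that replaces side $\alpha$ by the diagonal from $\alpha^-$ to $\beta^-$ and keeps the other sides.

This identifies the singularities along any path. The identification preserves orders, the singularity $s_L$, and the left end of every letter. Every singularity is the left end of some letter, so the identification depends only on the labelled endpoints of the path.

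The move replaces $h_\beta$ by $h_\beta+h_\alpha$. It therefore changes the formal sum $\sum_\gamma h_\gamma(\gamma^--\gamma^+)$ by
$$h_\alpha(\alpha^+-\beta^-)+h_\alpha(\beta^--\beta^+)=0.$$
At the start all $h_\gamma$ equal 1 and the sum telescopes. So at every stage
$$\sum_\gamma h_\gamma(\gamma^--\gamma^+)=s_L-s_R . \tag{8}$$
Here and below, $s_R$ means the right singularity of the *initial* permutation $\pi$.

Call a standard permutation *split at $C$* if it has the form
$$\begin{pmatrix}A&U&C&V&Z\\ Z&U'&C&V'&A\end{pmatrix},$$
where $U',V'$ are rearrangements of the possibly empty words $U,V$. Let $c$ be the position of $C$. By (1), the set
$$Y=\{P_0,Q_0\}\cup\{P_i,Q_i:c\le i\le d-1\}$$
is a union of singularities, one of which is $s_L$. We regard $Y$ as a set of singularities. The coefficients of its members on the left side of (8) add up to $h_A-h_C+h_Z$. Hence
$$s_R\notin Y\quad\Longrightarrow\quad\kappa=1. \tag{9}$$

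**Proposition 6.** *Suppose the labelled Rauzy diagram of $\pi$ has a split vertex $\sigma$ with $s_R\notin Y$. Then almost every $T_{\pi,\lambda}$ satisfies (a)–(d).*

*Proof.* Fix a loop at $\sigma$ with positive matrix, and let $K$ be the largest entry of that matrix. Just after this loop, $\max h_\alpha\le K\min h_\alpha$, whatever the earlier path was.

Given $r\ge1$ and $\varepsilon>0$, take $O$ from Lemma 5 with $m=r$. The length vectors at $\sigma$ that follow the loop and then land in $O$ form a nonempty open set. By (R3), almost every orbit enters it. By (9) and Lemma 5, $T$ then has an $\varepsilon$-switch with $\|T^{2N-r}\|<\varepsilon$.

Intersecting over all $r$ and all rational $\varepsilon$, we see that almost every $T$ is ergodic and has the halving property. Proposition 3 applies. ∎

If $\pi$ is itself split, we can take $\sigma=\pi$, since $P_d\notin Y$. **This proves Theorem 1 for $(3,2,1)$ and answers the question of Chaika and Eskin.** It also covers split permutations of every genus.

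## 5. All separating permutations

We now verify the hypothesis of Proposition 6 for every separating $\pi$. We use the following published results.

**(C1)** [KZ] A connected component of a stratum is determined by the list of orders, by whether it is hyperelliptic, and, when all orders are even, by the spin parity. For $g\le3$ the orders and parity suffice. A non-hyperelliptic component of even parity has $g\ge4$. Marked points do not affect this classification.

**(C2)** [Z, Appendix C] The parity is the Arf invariant of the quadratic form $q$ on $\mathbb F_2^d$ defined as follows: $q(e_i)=1$, and the associated bilinear form is 1 on $(e_i,e_j)$ exactly when the permutation inverts $i$ and $j$.

**(C3)** [Bo1] An unlabelled Rauzy class is determined by the component and the order of $s_L$.

**(C4)** [Bo2, Theorem 1.1 and §3] The letters label the outgoing horizontal separatrices. Consider the group of all permutations of these separatrices that respect their grouping into singularities and their cyclic orders, and fix those at $s_L$. In the non-hyperelliptic case, the relabellings of a vertex that Rauzy moves can reach form a subgroup of index at most two in this group.

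A subgroup of index at most two contains all squares. So, by (C4), Rauzy moves realize any 3-cycle of singularities that have equal order and differ from $s_L$.

### Block permutations

Let $[b_1,\dots,b_k]$ be the standard permutation that reverses consecutive blocks of interior letters of sizes $b_1,\dots,b_k$. It is split at every block of size 1. We record three facts.

*Singularities.* Consider a block occupying positions $v+1,\dots,v+b$. Its relations in (1) are
$$P_{v+j}\sim Q_{v+b-1-j}\quad(0\le j<b),\qquad P_{v+j}\sim Q_{v+b+1-j}\quad(0<j\le b).$$
So an even block links $P_v$ to $P_{v+b}$ and $Q_v$ to $Q_{v+b}$. An odd block links $P_v$ to $Q_v$ and $P_{v+b}$ to $Q_{v+b}$. The outer letters give $P_1\sim P_d\sim Q_1$ and $P_{d-1}\sim P_0\sim Q_{d-1}$.

It follows that the odd blocks cut the list of blocks into possibly empty stretches, with one singularity for each stretch. The last stretch gives $s_L$. An even block of size $b$ contributes $b$ to the order of its stretch. An odd block contributes $(b-1)/2$ to each of its two neighbouring stretches. If $C$ is a block of size 1, then $Y$ consists of the singularities to its right.

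*Parity.* Suppose all sizes lie in $\{1,2,4,5\}$. The plane spanned by $e_A,e_Z$ has Arf invariant 1. Its orthogonal complement has the basis $e_i+e_A+e_Z$, indexed by the interior letters. In this basis $q$ is an orthogonal sum over the blocks. On each block it is $x\mapsto\binom{|x|}2 \bmod 2$, where $|x|$ counts the nonzero coordinates.

The Arf invariant of such a summand is its majority value. This is 0 for sizes 1 and 2, and 1 for sizes 4 and 5. So the parity is
$$1+\#\{\text{blocks of size 4 or 5}\}\pmod 2 .$$

*Hyperellipticity.* The component contains a surface made of one horizontal cylinder. It is glued from a parallelogram whose slanted sides are $Z$ and whose horizontal sides carry the other letters, with generic lengths.

If exactly one block has size at least 2, erasing the marked points gives the order-reversing permutation, which is hyperelliptic.

Suppose instead that two blocks have size at least 2, and take a letter from each. These letters and $A$ lie in three distinct saddle connections, even after erasing marked points. They have the same cyclic order on the two boundary circles. A hyperelliptic involution would exchange the circles and force opposite cyclic orders. So the permutation is not hyperelliptic.

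### Proof of Theorem 1

*Case 1: $\pi$ is hyperelliptic.* Then $s_L$ or $s_R$ is a marked point. Take one block of size $2g-2$ or $2g-1$, according as there are one or two zeros. Add one block of size 1 for each marked point. Put these at the right end if $s_L$ is a marked point, and at the left end otherwise. Let $C$ be the last of them.

By (C1) and (C3), a labelled copy of this permutation lies in the diagram of $\pi$. If $s_L$ is a marked point, then $Y=\{s_L\}$. Otherwise $Y$ contains no marked point. Either way $s_R\notin Y$.

*Case 2: $\pi$ is not hyperelliptic.* Divide the singularities into singletons of even order and pairs of odd order. Since $\pi$ is separating, we can put $s_L$ and $s_R$ in different groups. If $s_L$ has odd order, choose its partner to have an order different from that of $s_R$ whenever this is possible.

Write $2^j$ for $j$ consecutive blocks of size 2. Represent a singleton of order $k$ by $2^{k/2}$, and a pair of orders $k',k$ by
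$$2^{(k'-1)/2},\ 3,\ 2^{(k-1)/2}.$$
Concatenate these lists with blocks of size 1 as separators, placing $s_L$ last. Let $C$ be the last separator. The resulting permutation has the same orders as $\pi$.

If all orders are even, this permutation has odd parity. If $\pi$ has even parity, we modify it as follows.

- If some order is at least 4, replace one occurrence of $2,2$ by $4$.
- Otherwise all orders are 0 or 2. As $g\ge4$, two singularities other than $s_L$ have order 2. Place them next to each other and replace their blocks $2,1,2$ by $5$.

Call the result $\sigma$. It has the orders and parity of $\pi$. If $g\ge4$, it has at least two blocks of size at least 2, because each block contributes at most 4 to $2g-2$. In that case it is not hyperelliptic. By (C1) and (C3), in every genus a labelled copy of $\sigma$ lies in the diagram of $\pi$.

If $s_L$ has even order, then $Y=\{s_L\}$. If it has odd order, then $Y$ consists of $s_L$ and one singularity with the order of its chosen partner. So $s_R\notin Y$, except possibly when all odd singularities other than $s_L$ have the same order as $s_R$.

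In this remaining situation there are at least three such singularities: they include $s_R$ and the chosen partner, and the total number of odd singularities is even. If $s_R\in Y$, a 3-cycle from (C4) leads to another labelled copy of $\sigma$ with $s_R\notin Y$.

In all cases Proposition 6 applies. ∎

## 6. Proof of Theorem 2

Fix $r\ge1$ and $\varepsilon>0$. Let $\mathcal U(r,\varepsilon)$ be the set of $\lambda$ for which $T=T_{\pi,\lambda}$ has an $\varepsilon$-switch with $\|T^{2N-r}\|<\varepsilon$.

The map $\lambda\mapsto T_{\pi,\lambda}\in\mathrm{Aut}(\mu)$ is continuous. So $\mathcal U(r,\varepsilon)$ is open. Ergodicity is a $G_\delta$ condition in $\mathrm{Aut}(\mu)$, so by (R3) it is residual in $\lambda$. By Proposition 3, it suffices to show that $\mathcal U(r,\varepsilon)$ is dense.

Fix a nonempty open set of lengths. By (R2) and (R3), there is a path from $\pi$ to a standard $\sigma$ whose simplex lies in this set. We extend the path by loops until
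$$\gcd(h_A,\ h_A+h_Z-h_C)=1 \tag{10}$$
for some interior letter $C$. Loops are used in a similar way to obtain coprime return times in [CF].

For an interior letter $y$ and an integer $t\ge0$, consider the following loop at $\sigma$.

1. Let $Z$ win until $y$ is last in the bottom row.
2. Let $y$ win $t$ full cycles against the letters after it in the top row.
3. Let $Z$ win until $A$ is again last in the bottom row.

The new return times satisfy
$$h_A'=h_A+h_Z,\qquad h_Z'=h_Z+th_y .$$
If an interior letter $C$ follows $y$ in the top row and precedes it in the bottom row, then also
$$h_C'=h_C+h_Z+2th_y,\qquad\text{so}\qquad \kappa'=\kappa-th_y. \tag{11}$$

By the Chinese remainder theorem, we can choose $t$ with $\gcd(h_A',h_Z')=\gcd(h_A,h_Z,h_y)$. The vector $h$ is always primitive, by (R1). So whenever $\gcd(h_A,h_Z)>1$, some choice of $y$ lowers it. After finitely many loops, $\gcd(h_A,h_Z)=1$.

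As $g\ge2$, the permutation $\sigma$ inverts some pair $y,C$ of interior letters. Apply the loop with $t$ a large multiple of $h_A+h_Z$. This keeps $h_A$ and $h_Z$ coprime, and makes $\kappa\ne0$ by (11).

Finally, the loop with $t=0$ adds $h_Z$ to every other return time and leaves $\kappa$ unchanged. Since $\gcd(h_A,h_Z)=1$, repeating it a suitable number of times gives (10).

Now fix the extended path and its vector $h$. By (10), there are integers $m\ge1$ and $a$ with $m\kappa-r=ah_A$. Apply Lemma 5 with this $m$, with $K=\max h_\alpha/\min h_\alpha$, and with tolerance $\varepsilon/(1+|a|)$. By (R1), some $\lambda$ in the given open set follows the path and lands in $O$. The corresponding $T$ has an $\varepsilon$-switch with
$$\|T^{2N-r}\|\le\|T^{2N-m\kappa}\|+|a|\,\|T^{h_A}\|<\varepsilon .$$
Hence $\mathcal U(r,\varepsilon)$ is dense. ∎
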